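\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\divi}{div}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\ep{\varepsilon}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calj}{\mathcal{J}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}

\numberwithin{equation}{section}

\begin{document}

\title{A Cayley theorem for arbitrary projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

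\begin{abstract}
A lattice polytope whose dimension is large compared with its degree is a Cayley polytope.
We prove the corresponding statement for all complex projective varieties.
If $X\subset\P^N$ has dimension $n>s(s+3)/2$ and the adjoint system $|K+(n-s)H|$ on a resolution of $X$ is empty,
then $X$ is covered by lines,
and by subvarieties whose codimension and degree are bounded in terms of $s$ alone.
No assumption is made on the singularities, the degree or the codimension of $X$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $P\subset\R^n$ be an $n$-dimensional lattice polytope,
and let $k$ be the least positive integer such that $kP$ has an interior lattice point.
The number $s=n+1-k$ is called the degree of $P$.
Batyrev and Nill \cite{BN} asked whether $P$ must be a Cayley polytope when $n$ is large compared with $s$.
Haase, Nill and Payne \cite{HNP} showed that this is so:
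for $s\geq1$, $P$ is a Cayley sum of polytopes in $\R^q$ with $q\leq(s^2+19s-4)/2$.
Recently Hofscheier and Kurylenko \cite{HK} proved that $P$ is a Cayley polytope as soon as $n>2s$.

Let $(X_P,L_P)$ be the polarized toric variety of $P$.
The interior lattice points of $kP$ index a basis of $H^0(K+kL_P)$ on a resolution of $X_P$.
Moreover, Ito \cite{It} proved that being a Cayley polytope of length $r+1$ is equivalent to $(X_P,L_P)$ being covered by $r$-planes.
Here an $r$-plane is a subvariety which is isomorphic, with its polarization, to $(\P^r,\calo(1))$, and a line is a $1$-plane.
So both the hypothesis and the conclusion of the question of Batyrev and Nill make sense for every polarized variety.
We show that the torus action is not needed to pass from one to the other.
The two sides are measured by the following numbers.

\begin{defn}\label{def}
Let $(X,L)$ be a polarized variety of dimension $n$ such that $|L|$ is base point free,
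and let $\tX\to X$ be a resolution of singularities. We put
\[
s(X,L)=n+1-\min\{k\geq1 \mid H^0(\tX,K_{\tX}+kL)\neq0\}.
\]
For $p\in X$, let $C_p$ be the union of $\{p\}$ and all lines on $X$ through $p$. We put
\[
c(X,L)=n-\dim C_p \quad\text{for general } p\in X.
\]
For $X\subset\P^N$ we always take $L=\calo_X(1)$, and write $s(X)$ and $c(X)$.
\end{defn}

Thus $s(X_P,L_P)$ is the degree of $P$, and $(X,L)$ is covered by lines exactly when $c(X,L)<n$.
Our main result says that each of these numbers bounds the other, independently of the dimension.

\begin{thm}\label{thm1}
Let $X\subset\P^N$ be any projective variety, and set $s=s(X)$. Then
\[
s\ \leq\ c(X)\ \leq\ \frac{s(s+3)}{2}.
\]
In particular, $X$ is covered by lines if $\dim X>s(s+3)/2$.

More generally, let $(X,L)$ be a polarized variety such that $|L|$ is base point free and $|aL|$ is birational onto its image, where $a\geq1$.
Then, with $s=s(X,L)$,
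\[
s\ \leq\ c(X,L)\ \leq\ as+\frac{s(s+1)}{2}.
\]
\end{thm}

By \cite{HNP}, a toric variety with small $s$ is covered by planes of bounded codimension.
This is false for smooth quadrics, which have $s=1$.
The next theorem is what replaces the Cayley decomposition in general.

\begin{thm}\label{thm2}
Let $X\subset\P^N$ be a projective variety of dimension $n$. Set $s=s(X)$ and $q=s(s+3)/2$, and assume $n>q$.
\begin{itemize}
\item[(1)] $X$ is covered by subvarieties of codimension at most $q$ and degree at most $(q+1)!$.
\item[(2)] $X$ is covered by $r$-planes for every $r\geq 1$ with $n\geq\binom{q+r}{r}+r-1$.
\end{itemize}
\end{thm}

Conversely, a covering as in (1) bounds $s(X)$ (Remark \ref{converse}).

Varieties with $s\leq1$ belong to classical adjunction theory \cite{BS};
H\"oring \cite{Ho} treats this case for arbitrary nef and big $L$.
Andreatta and Fontanari \cite{AF} ask to what extent the emptiness of further adjoint systems forces $K_{\tX}$ to be negative.
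For large $s$ and singular non-toric $X$, we know of no earlier statement giving even uniruledness.
Corollary \ref{pseff} is a result in this direction.
Another consequence is that a variety of dimension at least $6$ whose general surface section has geometric genus zero
is covered by lines (Corollary \ref{sections}).

The lower bound in Theorem \ref{thm1} is attained for every $s$, by smooth hypersurfaces of degree $s+1$ and dimension at least $s$.
The quadratic Veronese embedding of $\P^{2s}$ has $c=2s$, so the upper bound is attained for $s=1$.
In view of \cite{HK} one may hope that $c(X)\leq 2s(X)$ always holds.
We have not been able to prove this; our bound is quadratic, like that of \cite{HNP}.

\vspace{2mm}
The proof takes place at a general point $p$.
Truncating the Taylor series of a coordinate function gives, for each $j$, a divisor in $|jL|$ of multiplicity at least $j+1$ at $p$.
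Divisors of this kind were used by Pukhlikov \cite{Pu} and by Ito and Miura \cite{IM}.
If no line passes through $p$, their tangent cones meet transversally.
This local fact goes back to Jennings \cite{Je} and Landsberg \cite{La1}.
The main point of this paper is that transversality lets about $\sqrt{2n}$ of these divisors enter one multiplier ideal with coefficients close to one,
and that each of them then lowers by one the degree in which an adjoint form appears.

\vspace{2mm}
Ito \cite{It} also characterized varieties covered by lines through the Seshadri constant $\ep(X,L;1)$ at a very general point.
The same divisors show that his criterion comes with a gap.

\begin{thm}\label{thm3}
For a projective variety $X\subset\P^N$ of dimension $n$, the following conditions are equivalent.
\begin{itemize}
\item[i)] $X$ is covered by lines,
\item[ii)] $\ep(X,L;1)=1$,
\item[iii)] $\ep(X,L;1)<(n+1)/n$.
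\end{itemize}
The number $(n+1)/n$ cannot be replaced by a larger one.
\end{thm}

Section \ref{prelim} collects what we need on multiplier ideals and osculating lines.
Theorem \ref{thm1} is proved in Section \ref{main}.
Section \ref{planes} contains Theorem \ref{thm2} and the corollaries, and Section \ref{seshadri} contains Theorem \ref{thm3}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and conventions}

We work over $\C$. Varieties are irreducible and reduced, but need not be normal.
A polarized variety is a projective variety of positive dimension together with an ample line bundle.
We say that $X$ is covered by subvarieties of some kind if one of them passes through a general point.

The resolution $\tX\to X$ is projective and is an isomorphism over the smooth locus. The pull-back of $L$ is again denoted by $L$.
The space $H^0(\tX,K_{\tX}+kL)$ does not depend on the resolution.
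By Kawamata--Viehweg vanishing, its dimension is given for $k\geq1$ by a polynomial of degree $n$, so $0\leq s(X,L)\leq n$.
As $L$ is effective, for $0\leq h<n$ we have
\begin{equation}\label{eq_s}
s(X,L)\leq h \iff H^0(\tX,K_{\tX}+(n-h)L)=0 .
\end{equation}

When $|L|$ is base point free, it maps a curve of $L$-degree one finitely and birationally, hence isomorphically, onto a line.
So the lines on $X$ are parametrized by the Chow variety of $1$-cycles of degree one, which is projective.
Only finitely many of them join two given points.
It follows that $\dim C_p$ is upper semicontinuous in $p$, and $c(X,L)$ is well defined.

\subsection{Multiplier ideals}

Let $Y$ be a smooth projective variety of dimension $m$.
For non-zero ideal sheaves $\fa_i$ and rational numbers $b_i\geq0$, let $\calj=\calj(\prod_i\fa_i^{b_i})$ be the multiplier ideal.
We use three standard facts; see \cite[Chapter 9]{Laz}.
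\begin{itemize}
\item[(M1)] If $\sum_i b_i\ord_p\fa_i\geq m$, then $\calj_p\neq\calo_{Y,p}$.
\item[(M2)] $\calj$ can only grow when the $\fa_i$ are enlarged. The multiplier ideal of a divisor with simple normal crossings and coefficients in $[0,1)$ is trivial. Both statements are local.
\item[(M3)] (Nadel vanishing) If $L$ is nef and big, each $\fa_i\otimes\calo(d_iL)$ is globally generated, and $k$ is an integer with $k>\sum_i b_id_i$, then $H^1(Y,\calo(K_Y+kL)\otimes\calj)=0$.
\end{itemize}

\subsection{Osculating lines}\label{osc}

Let $(X,L)$ and $a$ be as in the second part of Theorem \ref{thm1}, and let $n=\dim X$.
For $X\subset\P^N$ we take $a=1$.
Choose $x_0,\ldots,x_n\in H^0(X,L)$ without common zeros. They define a finite morphism $\pi:X\to\P^n$.
Since $|aL|$ is birational, for general $y\in H^0(X,aL)$ the function $y/x_0^a$ generates $\C(X)$ over $\C(\P^n)$.
Hence there is a non-empty Zariski open set $U_0\subset\C^n=\{x_0\neq0\}$ over which $\pi$ is \'etale,
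and such that $(\pi,y/x_0^a)$ identifies $\pi^{-1}(U_0)$ with a closed subvariety of $U_0\times\C$.

Fix a ball $U\subset U_0$ and one sheet of $\pi$ over $U$.
This sheet is the graph of a holomorphic function $\phi$ on $U$. Write
\[
\phi(u+v)=\sum_{j\geq0}F_j(u,v),
\]
where $F_j$ is holomorphic in $u\in U$ and is a homogeneous polynomial of degree $j$ in $v\in\C^n$.
The left side has the same gradient with respect to $u$ and to $v$, so
\begin{equation}\label{eq_grad}
\nabla_uF_j=\nabla_vF_{j+1}.
\end{equation}
For $u\in U$ we consider the cone
\[
\Sigma_u=\{v\in\C^n\mid F_j(u,v)=0\text{ for all }j>a\}.
\]
For a cone $\Lambda\subset\C^n$, let $\overline{\Lambda}$ be the closure of $u+\Lambda$ in $\P^n$.

\begin{lem}\label{lift}
Let $u\in U$, and let $p\in X$ be the point over $u$ on the chosen sheet.
\begin{itemize}
\item[(1)] If $\Lambda\subset\Sigma_u$ is an irreducible closed algebraic cone, then some subvariety $Z\subset X$ through $p$ is mapped birationally onto $\overline{\Lambda}$ by $\pi$.
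If $\Lambda$ is a linear subspace of dimension $r$, then $Z$ is an $r$-plane.
\item[(2)] $\dim\Sigma_u=\dim C_p$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The graph of the polynomial $u+v\mapsto\sum_{j\leq a}F_j(u,v)$ over $(u+\Lambda)\cap U_0$ is irreducible,
and near $p$ it lies in the graph of $\phi$. Hence it lies in $\pi^{-1}(U_0)$. Let $Z$ be its closure in $X$.
Then $Z\to\overline{\Lambda}$ is finite and birational, so it is an isomorphism when $\Lambda$ is linear.

(2) A line through $p$ is mapped isomorphically onto $\overline{\C v}$ for some $v\neq0$, and $y$ restricts on it to a form of degree $a$.
Hence $v\in\Sigma_u$. With (1) this gives $\pi(C_p)=\overline{\Sigma_u}$, and $\pi$ is finite.
\end{proof}

The next proposition is a form of Jennings' theorem on the singularities of contact cones \cite{Je}.
It is also close to the results of Landsberg \cite{La1}, \cite{La2} on lines which osculate at a general point.
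We give a direct proof of the version we need.

\begin{prop}\label{transversal}
There is a set $B\subset U$ of measure zero with the following property.
Let $u\in U\setminus B$, $v\in\C^n\setminus\Sigma_u$ and $k>a$.
If $F_{a+1},\ldots,F_k$ vanish at $(u,v)$, then $\nabla_vF_{a+1},\ldots,\nabla_vF_k$ are linearly independent at $(u,v)$.
\end{prop}

\begin{proof}
For $k>a$, let $S_k\subset U\times\C^n\times\C^{k-a}$ be the analytic set of points $(u,v,\lambda)$, $\lambda=(\lambda_{a+1},\ldots,\lambda_k)$, at which
\[
F_{a+1}=\cdots=F_k=0,\qquad \sum_{j=a+1}^k\lambda_j\nabla_vF_j=0,\qquad\lambda_k=1 .
\]
Write each $S_k$ as a countable union of locally closed complex submanifolds.
Let $B$ be the set of all critical values of the projections of these manifolds to $U$, for all $k$.
It has measure zero by Sard's theorem.

Let $(u,v,\lambda)\in S_k$ with $u\notin B$, and let $\dot u\in\C^n$.
Then $\dot u$ lifts to a tangent vector $(\dot u,\dot v,\dot\lambda)$ at $(u,v,\lambda)$ of a manifold contained in $S_k$.
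Differentiating $F_j=0$ along it gives
\[
\nabla_uF_j\cdot\dot u+\nabla_vF_j\cdot\dot v=0\qquad(a<j\leq k).
\]
Multiply by $\lambda_j$ and sum over $j$. The terms with $\dot v$ cancel.
Since $\dot u$ is arbitrary, (\ref{eq_grad}) yields
\[
\sum_{j=a+1}^k\lambda_j\nabla_vF_{j+1}=0\quad\text{at }(u,v).
\]
Pairing with $v$ and using Euler's formula, we get $\sum_j(j+1)\lambda_jF_{j+1}=0$, that is, $F_{k+1}(u,v)=0$.
Thus $(u,v,(0,\lambda))\in S_{k+1}$. By induction all $F_j$ with $j>a$ vanish at $(u,v)$, so $v\in\Sigma_u$.

Now suppose that the gradients in the statement satisfy a non-trivial linear relation, and let $k'\leq k$ be the largest index occurring in it.
After rescaling, the relation gives a point $(u,v,\lambda)\in S_{k'}$. Hence $v\in\Sigma_u$, a contradiction.
\end{proof}

A countable union of proper subvarieties has measure zero.
So we can, and from now on do, fix $u\in U\setminus B$ such that the point $p$ over it is very general in $X$.
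We translate the coordinates so that $u=0$, and write $F_j(v)=F_j(0,v)$ and $\Sigma=\Sigma_0$. By Lemma \ref{lift},
\begin{equation}\label{eq_dim}
\dim\Sigma=n-c(X,L).
\end{equation}

\section{Proof of Theorem \ref{thm1}}\label{main}

We begin with the construction of adjoint forms.

\begin{prop}\label{nonvanishing}
Let $Y$ be a smooth projective variety of dimension $m$, let $\rho=(x_0:\cdots:x_m):Y\to\P^m$ be a morphism, and put $L=\rho^*\calo(1)$.
Let $p\in Y$ be a point over $(1:0:\cdots:0)$ at which $\rho$ is \'etale.
Let $a\geq1$ and $y\in H^0(Y,aL)$, and let $\sum_{j\geq0}G_j(v)$ be the expansion of $y/x_0^a$ at $p$ into homogeneous forms in the coordinates $v_i=x_i/x_0$.
Let $h\geq0$ be an integer, and assume that
\begin{itemize}
\item[(a)] $m>ah+h(h+1)/2$;
\item[(b)] for $a<k\leq a+h+1$, the gradients of $G_{a+1},\ldots,G_k$ are linearly independent at every non-zero common zero of these forms.
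\end{itemize}
Then $H^0(Y,K_Y+(m-h)L)\neq0$.
\end{prop}

\begin{proof}
Note that $L$ is base point free and big. For $a\leq j\leq a+h$, put
\begin{equation}\label{eq_f}
f_j=x_0^{j-a}y-\sum_{i=0}^jx_0^{j-i}G_i(x_1,\ldots,x_m)\ \in H^0(Y,jL).
\end{equation}
Near $p$ we trivialize $L$ by $x_0$. Then $f_j=G_{j+1}+G_{j+2}+\cdots$, so $\ord_pf_j\geq j+1$.

\vspace{2mm}
We claim that $p$ has a Euclidean neighbourhood $W$ with the following property:
if $z\in W\setminus\{p\}$, $a\leq i\leq a+h$ and $f_a(z)=\cdots=f_i(z)=0$, then $df_a,\ldots,df_i$ are linearly independent at $z$.
Otherwise this fails, for some fixed $i$, at a sequence of points with coordinates $v_\nu\to0$, $v_\nu\neq0$.
We may assume that $v_\nu/|v_\nu|$ converges to a unit vector $w$. Then
\[
|v_\nu|^{-j-1}f_j(v_\nu)\to G_{j+1}(w),\qquad |v_\nu|^{-j}\nabla f_j(v_\nu)\to\nabla G_{j+1}(w).
\]
So $G_{a+1},\ldots,G_{i+1}$ vanish at $w$ and have dependent gradients there, contrary to (b).
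This proves the claim. We shrink $W$ so that $\rho$ is injective on it.

\vspace{2mm}
Let $\fn\subset\calo_Y$ be the ideal sheaf generated by $x_1,\ldots,x_m$, and let $(f_i)$ be the ideal sheaf generated by $f_i$. Define
\[
\fb_j=\sum_{i=a}^j(f_i)\,\fn^{j-i}\qquad(a\leq j\leq a+h).
\]
These ideals are non-zero, since $G_{a+1}\neq0$ by (b).
The sheaves $\fn\otimes\calo(L)$ and $\fb_j\otimes\calo(jL)$ are globally generated, and
\[
\ord_p\fn=1,\qquad\ord_p\fb_j\geq j+1 .
\]
On $W\setminus\{p\}$ the ideal $\fn$ is trivial and $\fb_j=(f_a,\ldots,f_j)$.

For a rational number $\delta>0$, set
\[
b_j=1-\delta\quad(a\leq j<a+h),\qquad b_{a+h}=(h+1)\delta,
\]
and $b=m-\sum_{j=a}^{a+h}(j+1)b_j$.
As $\delta\to0$, the number $b$ tends to $m-ah-h(h+1)/2$, which is positive by (a).
Fix $\delta$ so small that $b>0$ and $0<b_j<1$ for all $j$, and consider
\[
\calj=\calj\Bigl(\fn^{b}\cdot\prod_{j=a}^{a+h}\fb_j^{b_j}\Bigr).
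\]

By the choice of $b$ and (M1), $\calj$ is non-trivial at $p$.
Let $z\in W\setminus\{p\}$, and let $i\leq a+h$ be the largest index with $f_a(z)=\cdots=f_i(z)=0$ (put $i=a-1$ if $f_a(z)\neq0$).
At $z$, the ideal $\fb_j$ is trivial for $j>i$ and contains $f_j$ for $j\leq i$.
By the claim, $\sum_{j=a}^ib_j\divi(f_j)$ has simple normal crossings at $z$, with coefficients less than one.
Hence $\calj$ is trivial at $z$ by (M2).
Therefore $p$ is an isolated point of the scheme defined by $\calj$, and
\[
H^0(Y,\calo(K_Y+(m-h)L)\otimes\calo_Y/\calj)\neq0 .
\]
On the other hand,
\[
b+\sum_jjb_j=m-\sum_jb_j=m-h-\delta<m-h .
\]
By (M3), every element of the space above lifts to $H^0(Y,K_Y+(m-h)L)$.
\end{proof}

The lower bound for $c(X,L)$ comes from the usual deformation theory of rational curves.

\begin{lem}\label{free}
Suppose that $c=c(X,L)<n$. Then $K_{\tX}+tL$ is not pseudo-effective for $t\leq n-c$.
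\end{lem}

\begin{proof}
We regard $p$ as a point of $\tX$.
The morphisms $g:\P^1\to\tX$ with $g(0)=p$ and $\deg g^*L=1$ are parametrized by countably many varieties.
By Lemma \ref{lift}, every linearly parametrized line $\P^1\to\overline{\Sigma}$ sending $0$ to $\pi(p)$ comes from such a $g$,
and by (\ref{eq_dim}) these parametrized lines depend on $(n-c-1)+2$ parameters.
Hence one of the varieties has dimension at least $n-c+1$. For a member $g$ of it,
\[
h^0(\P^1,g^*T_{\tX}(-1))\geq n-c+1
\]
by \cite[II.1.7]{Ko}. Since $p$ is very general, $g$ is free \cite[II.3.11]{Ko}.
So the left side equals $-\deg g^*K_{\tX}$, and the deformations of $g$ dominate $\tX$.
The divisor $K_{\tX}+tL$ has negative degree on these curves for $t\leq n-c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The first statement is the case $a=1$ of the second. Write $s=s(X,L)$ and $c=c(X,L)$.
The inequality $s\leq c$ is clear if $c=n$, and follows from Lemma \ref{free} and (\ref{eq_s}) if $c<n$.

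For the other inequality, suppose that $c>as+s(s+1)/2$. In particular $c>s$.
Choose a general flag of linear subspaces
\[
\C^n=\Lambda_n\supset\Lambda_{n-1}\supset\cdots\supset\Lambda_c,\qquad\dim\Lambda_i=i,
\]
and let $Y_i\subset\tX$ be the preimage of $\overline{\Lambda_i}$.
We check by descending induction that $Y_i$ is a smooth variety of dimension $i$ on which $L$ is nef and big.
This holds for $Y_n=\tX$. Assume it for some $i>c$.
Then $Y_{i-1}$ is a general member of a subsystem of $|L|$ on $Y_i$ whose base points lie over $0$, where $Y_i\to\overline{\Lambda_i}$ is \'etale.
So $Y_{i-1}$ is smooth, by Bertini's theorem away from these points and by \'etaleness at them.
It is connected because $i\geq2$ and hence $H^1(Y_i,-L)=0$.
Finally $L$ is big on it, since $Y_{i-1}\to\overline{\Lambda_{i-1}}$ is \'etale at $p$.

By (\ref{eq_dim}), we have $\Lambda_c\cap\Sigma=\{0\}$.
By Proposition \ref{transversal}, for each $k>a$ the equations $F_{a+1}=\cdots=F_k=0$ define a subscheme of $\P^{n-1}\setminus\P(\Sigma)$
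which is empty or smooth of codimension $k-a$.
The general subspace $\P(\Lambda_c)$ is transversal to these subschemes for $k\leq a+s+1$.
Hence the forms $G_j=F_j|_{\Lambda_c}$ satisfy condition (b) of Proposition \ref{nonvanishing} with $h=s$.
Condition (a), with $m=c$, is our assumption. Applying the proposition to $Y_c\to\overline{\Lambda_c}\cong\P^c$, we find
\[
H^0(Y_c,K_{Y_c}+(c-s)L)\neq0 .
\]

For $k\geq1$ and $i>c$ we have $H^1(Y_i,K_{Y_i}+kL)=0$ by Kawamata--Viehweg vanishing. So the residue map
\[
H^0(Y_i,K_{Y_i}+(k+1)L)\to H^0(Y_{i-1},K_{Y_{i-1}}+kL)
\]
is surjective. Starting from $k=c-s\geq1$ and lifting $n-c$ times, we obtain $H^0(\tX,K_{\tX}+(n-s)L)\neq0$.
This contradicts (\ref{eq_s}).
\end{proof}

\section{Planes and linear sections}\label{planes}

In this section $X\subset\P^N$, so that $a=1$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Set $c=c(X)$. By Theorem \ref{thm1}, $c\leq q<n$.
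Let $\Sigma'$ be an irreducible component of $\Sigma$ of dimension $n-c$, and put
\[
V=\{v\in\C^n\mid F_2(v)=\cdots=F_{c+1}(v)=0\}\supset\Sigma .
\]
Let $V'$ be an irreducible component of $V$ containing $\Sigma'$.
If $V'$ had a point outside $\Sigma$, Proposition \ref{transversal} would give $\dim V'=n-c$, and so $V'=\Sigma'$, which is absurd.
Hence $V'\subset\Sigma$, and $\Sigma'=V'$ is a component of $V$.

(1) As in \cite{La2}, B\'ezout's theorem now gives $\deg\Sigma'\leq(c+1)!$.
By Lemma \ref{lift}, $p$ lies on a subvariety of $X$ of codimension $c$ and degree $\deg\Sigma'$.
The points of $X$ lying on a subvariety of codimension $c$ and degree at most $(c+1)!$ form a constructible set.
It contains the very general point $p$, hence a dense open set.

(2) Choose a non-zero $w\in\Sigma'$ which lies on no other component of $V$, and put $\Lambda_1=\C w$.
Suppose that $\Lambda_i\subset V$ is a linear subspace of dimension $i<r$ containing $w$, and let $\Lambda'$ be a complement of it in $\C^n$.
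For $w'\in\Lambda'$, we have $\Lambda_i+\C w'\subset V$ provided that $F_j(v+w')=0$ for all $v\in\Lambda_i$ and $2\leq j\leq c+1$.
The part of $F_j(v+w')$ of degree $j$ in $v$ vanishes already.
The coefficients of the monomials of lower degree in $v$ are $\binom{i+j-1}{i}$ forms of positive degree in $w'$.
Their total number is
\[
\sum_{j=2}^{c+1}\binom{i+j-1}{i}=\binom{c+i+1}{i+1}-1\leq\binom{q+r}{r}-1\leq n-r<\dim\Lambda' .
\]
So they have a common zero $w'\neq0$.
By induction we obtain a linear subspace $\Lambda_r\subset V$ of dimension $r$ containing $w$.
By the choice of $w$ it lies in $\Sigma'$, and Lemma \ref{lift} gives an $r$-plane through $p$.
The union of all $r$-planes in $X$ is closed, so it is $X$.
\end{proof}

\begin{rem}\label{converse}
Suppose that $X\subset\P^N$ is covered by subvarieties $Z$ of positive dimension, codimension $e$ and degree $d$.
On a hypersurface of degree $d$, the cone of lines through a point is cut out by $d$ equations.
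A general projection of $Z$ onto a hypersurface is finite and birational, so $c(Z)\leq d-1$.
By semicontinuity on $Z$, and by Theorem \ref{thm1}, we get $s(X)\leq c(X)\leq e+d-1$.
Hence, for any collection of projective varieties of arbitrary dimensions, the following are equivalent:
$s$ is bounded; $c$ is bounded; the varieties are covered by subvarieties of bounded codimension and bounded degree.
\end{rem}

The hypothesis on $s(X)$ can be checked on linear sections.
Below, the geometric genus of a variety means that of a resolution.

\begin{cor}\label{sections}
Let $X\subset\P^N$ be a projective variety of dimension $n>m(m+3)/2$, where $m\geq1$.
If a general $m$-dimensional linear section of $X$ has geometric genus zero, then $X$ is covered by lines, and $c(X)\leq m(m+3)/2$.
\end{cor}

\begin{proof}
The preimage $Y\subset\tX$ of the linear section is a resolution of it, and $K_Y=(K_{\tX}+(n-m)L)|_Y$.
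A non-zero section of $K_{\tX}+(n-m)L$ would not vanish identically on a general $Y$.
So $s(X)\leq m$ by (\ref{eq_s}), and Theorem \ref{thm1} applies.
\end{proof}

For $m=1$ this is the classical fact that a variety of dimension at least three with rational curve sections is covered by lines.
The Veronese surface shows that dimension two is not enough.

\begin{cor}\label{pseff}
Let $X\subset\P^N$ be a projective variety of dimension $n$, and let $h\geq0$ be an integer such that $t=n-h(h+3)/2$ is positive.
If $K_{\tX}+tL$ is pseudo-effective, or if $X$ is not uniruled, then
\[
H^0(\tX,K_{\tX}+(n-h)L)\neq0 .
\]
\end{cor}

\begin{proof}
Otherwise $s(X)\leq h$, and so $c(X)\leq n-t<n$ by Theorem \ref{thm1}.
Then $X$ is covered by lines, and $K_{\tX}+tL$ is not pseudo-effective by Lemma \ref{free}.
\end{proof}

\section{Lines and Seshadri constants}\label{seshadri}

For a very general point $p\in X$, the Seshadri constant is
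\[
\ep(X,L;1)=\inf_{C\ni p}\frac{L\cdot C}{\mult_pC},
\]
the infimum being taken over all curves on $X$ through $p$; see \cite[Chapter 5]{Laz}.
At points of $X\subset\P^N$ which lie on no line, lower bounds in terms of the degree of $X$, or of the degrees of its equations,
were given by Bauer \cite{Ba}, Chan \cite{Ch}, and Ito and Miura \cite{IM}.
At a very general point the dimension alone suffices.

\begin{prop}\label{gap}
Let $(X,L)$ and $a$ be as in the second part of Theorem \ref{thm1}, with $\dim X=n$.
If $(X,L)$ is not covered by lines, then
\[
\ep(X,L;1)\geq\frac{n+a}{n+a-1}.
\]
\end{prop}

\begin{proof}
We use the notation of Subsection \ref{osc}. By (\ref{eq_dim}), $\Sigma=\{0\}$.
The forms $F_{a+1},\ldots,F_{a+n}$ have no common zero $v\neq0$.
Indeed, at such a point their $n$ gradients would be independent by Proposition \ref{transversal}, while they all annihilate $v$ by Euler's formula.

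Let $C$ be a curve through $p$, and let $v\neq0$ lie in its tangent cone.
Then $F_{j+1}(v)\neq0$ for some $j$ with $a\leq j\leq a+n-1$.
The section $f_j\in H^0(X,jL)$ defined as in (\ref{eq_f}) has initial form $F_{j+1}$ at $p$, so it does not vanish identically on $C$.
Hence $j\,L\cdot C\geq(j+1)\mult_pC$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Since $L$ is very ample, $\ep(X,L;1)\geq1$. Thus i) implies ii), which implies iii).
By Proposition \ref{gap} with $a=1$, iii) implies i).

For the last assertion we use the curves considered in \cite{IM}.
Let $X\subset\P^{n+1}$ be a general hypersurface of degree $n+1$. It is not covered by lines.
In affine coordinates centred at a very general point $p$, write its equation as $g_1+\cdots+g_{n+1}=0$, with $g_i$ homogeneous of degree $i$.
As no line on $X$ passes through $p$, the $g_i$ form a regular sequence. So
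\[
g_1=\cdots=g_{n-1}=g_n+g_{n+1}=0
\]
defines a one-dimensional complete intersection contained in $X$, of degree $(n+1)(n-1)!$ and of multiplicity at least $n!$ at $p$.
One of its components $C$ satisfies $L\cdot C\leq\frac{n+1}{n}\mult_pC$.
Together with Proposition \ref{gap}, this gives $\ep(X,L;1)=(n+1)/n$.
\end{proof}

\end{document}
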